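\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={5.8in,8.8in},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\i}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\h}{\mathfrak h}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title{On the inverse spectral problem for Schr\"odinger operators with a Coulomb tail}
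\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Schr\"odinger operators on $L^2(\R^3)$ whose potential equals $-\beta/r+a(\omega)/r^2$ outside some ball, with $\beta>0$. Inside the ball it is an arbitrary real square integrable function. In the class where $a$ satisfies two generic conditions, we prove that the negative eigenvalues determine the whole potential up to an orthogonal transformation. A single Rydberg series is already sufficient. No symmetry, smallness or analyticity is required, and the tail is not supposed to be known. The eigenvalues also determine axially symmetric potentials whose tail is that of a charge and a dipole, for all but countably many dipole moments. The proof rests on the analytic independence of the gamma quotients in the connection formula for Whittaker functions.
\end{abstract}

\tableofcontents

\section{Introduction}

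Let $H=-\Delta+V$ act in $L^2(\R^3)$, where $V$ is real, locally square integrable, and satisfies
\begin{equation}\label{tail}
V(r\omega)=-\frac{\beta}{r}+\frac{a(\omega)}{r^2},\qquad \omega\in\bS^2,\quad r\text{ large enough},
\end{equation}
with $\beta>0$ and $a\in C^\infty(\bS^2)$. We denote the class of these potentials by $\cP$. We call \eqref{tail} the \emph{tail} of $V$, and the remaining part its \emph{core}. The core can be of any size and can contain Coulomb singularities. Such operators describe an electron bound to a positive ion. The choice $a=p\cos\theta$ is a standard model for a polar molecular ion, see for example \cite{DKG}.

The operator $H$ is self-adjoint on $H^2(\R^3)$. Its negative spectrum consists of infinitely many eigenvalues, which accumulate at $0$. These are the quantities measured in spectroscopy, and our question is whether they determine $V$.

One might expect a negative answer. Already in dimension $1$ one usually needs two spectra \cite{Bo}, and the harmonic oscillator has an infinite-dimensional family of isospectral deformations \cite{MT}. We shall see, however, that the answer is positive for typical tails, and that a small part of the spectrum is enough. By a \emph{Rydberg series} of $H$ we mean a sequence of eigenvalues of the form
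\begin{equation}\label{rydberg}
E_n=-\frac{\beta^2}{4(n-\mu_n)^2},\qquad n\geqslant n_0,\qquad \mu_n\to\mu\in\R\setminus\Z .
\end{equation}
The number $\mu$ is its \emph{quantum defect}.

Our assumptions concern only the function $a$. Let $m_j^2$ be the eigenvalues, repeated according to multiplicity, of
\[
A:=-\Delta_{\bS^2}+\tfrac14+a,
\]
with $m_j\in[0,\infty[\,\cup\,\i\,]0,\infty[$. Let $b_0(\omega):=\frac12\big(a(\omega)-a(-\omega)\big)$ and $b_{n+1}:=\nabla b_0\cdot\nabla b_n$, the gradients being taken on the sphere. We say that $a$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] The numbers $\cos(2\pi m_j)$ are pairwise distinct, and $|\sin(2\pi m_j)|\geqslant C^{-1}\e^{-C|m_j|}$ for some $C>0$.
\item[(A2)] The functions $b_0,b_1,b_2,\dots$ separate the points of $\bS^2$.
\end{enumerate}

The results of the paper are as follows.
\begin{enumerate}
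\item For $a$ in a residual subset of $C^\infty(\bS^2,\R)$ and almost every constant $c$, the function $a+c$ is admissible (Proposition \ref{generic}).
\item If $a$ is admissible, then $H$ has infinitely many Rydberg series, whatever the core (Proposition \ref{existence} and Theorem \ref{main}).
\item Let $V,V'\in\cP$ have admissible $a,a'$. If $H$ and $H'$ have the same negative eigenvalues, or merely one Rydberg series in common, then $V'=V\circ O$ for some $O\in\mathrm O(3)$ (Theorem \ref{main}).
\item Among axially symmetric potentials with $a=p\cos\theta$ and a mild bound on their singularities, the negative eigenvalues determine $V$, provided that $p$ avoids a fixed countable set (Theorem \ref{dipole}).
\end{enumerate}

Here is why one sequence of numbers can encode a function of three variables. Outside the core, $H$ is a direct sum of the Whittaker operators
\[
-\partial_r^2+\Big(m_j^2-\frac14\Big)\frac1{r^2}-\frac\beta r,
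\]
which Derezi\'nski and Richard \cite{DR} studied for arbitrary complex parameters. Write the energy as $E=-\beta^2/(4\nu^2)$. The eigenvalue equation involves functions analytic at $E=0$, which carry the information about the core, together with $\e^{2\pi\i\nu}$ and the quotients
\begin{equation}\label{G}
G_j(\nu):=\nu^{-2m_j}\,\frac{\Gamma(\nu+\frac12+m_j)}{\Gamma(\nu+\frac12-m_j)}.
\end{equation}
If $2m_j$ is an integer, then $G_j$ is a polynomial in $E$. Under (A1), on the contrary, the $G_j$ satisfy no analytic relation over the convergent power series in $E$. An identity which holds along a Rydberg series therefore remains true when the $G_j$ are varied independently. This amounts to varying the boundary condition on a sphere around the core, separately in each channel. We obtain in this way the principal minors of the Dirichlet-to-Neumann operator, and then the operator itself.

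Let us compare this with earlier work. The description of Rydberg series by analytic functions of the energy is the basis of \emph{quantum defect theory}, for which we refer to Seaton \cite{Se}. In one channel, the extrapolation of a series to positive energies is classical. In dimension $1$, one spectrum also determines a potential which is known on half of the interval \cite{HL}. In higher dimensions, the Borg--Levinson theorem of \cite{NSU} covers general potentials, but its data include the boundary values of all eigenfunctions. Results on $\R^d$ which use eigenvalues alone typically need the spectra for all small values of the Planck constant. They concern radial potentials \cite{DHV}, analytic potentials with symmetries \cite{GU,GUW,He}, or, recently, generic wells in dimension $2$ through their Birkhoff normal form \cite{Gen}. A survey is given in \cite{DH}. We do not know of a published result in which the eigenvalues of one operator determine an arbitrary non-smooth and non-symmetric core.

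Several ingredients of the proof have a history. Proposition \ref{independence} is in the spirit of H\"older's theorem on the gamma function. It uses the principle, familiar from the work of \'Ecalle and Ramis, that the Stokes phenomenon preserves relations with convergent coefficients, see \cite{PS}. The recovery of a symmetric matrix from its principal minors is due to Engel and Schneider \cite{ES}. The last step is the uniqueness theorem of Sylvester and Uhlmann \cite{SU}, in its version for unbounded potentials.

The paper is arranged as follows. Section \ref{special} deals with special functions and contains the independence result. Section \ref{inverse} treats the operator $H$ and ends with the cases left open. Genericity is proved in the Appendix.

\subsection{Notation}

We write $\N=\{0,1,2,\dots\}$, and $\langle f|g\rangle=\int fg$ for the bilinear pairing. Powers are principal branches. The antipodal map acts on $L^2(\bS^2)$ by $(Jf)(\omega)=f(-\omega)$. Sequences are multiplied componentwise, and $\one=(1,1,\dots)$. A symmetric matrix $(M_{ij})$ is \emph{connected} if the graph whose edges are the pairs $i\neq j$ with $M_{ij}\neq0$ is connected. A prime always refers to a second potential $V'$, and never to a derivative.

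\section{Whittaker functions near the threshold}\label{special}

In this section we fix $\beta,R>0$ and a countable family of numbers $m_j\in\,]0,\infty[\,\cup\,\i\,]0,\infty[$, not necessarily distinct. We assume that only finitely many of them are imaginary, and that
\begin{equation}\label{family}
\#\{j\mid |m_j|\leqslant t\}\leqslant C(1+t^2),\qquad |\sin(2\pi m_j)|\geqslant C^{-1}\e^{-C|m_j|}.
\end{equation}
The indices $j$ are called \emph{channels}. We set $q_j:=\e^{2\pi\i m_j}$ and $\gamma_j:=\cos(2\pi m_j)\in\R$.

\subsection{Solutions which are entire in the energy}

Since $2m_j\notin\Z$, the equation
\begin{equation}\label{radial}
\Big(-\partial_r^2+\Big(m_j^2-\frac14\Big)\frac1{r^2}-\frac\beta r-E\Big)u=0
\end{equation}
has the two solutions
\[
u_j^\pm(r,E)=\Big(\frac rR\Big)^{\frac12\pm m_j}\sum_{n=0}^\infty a_nr^n,\qquad n(n\pm2m_j)a_n=-\beta a_{n-1}-Ea_{n-2},
\]
where $a_0=1$ and $a_{-1}=0$. They are entire in $E$, and $u_j^-\partial_ru_j^+-u_j^+\partial_ru_j^-=2m_j/R$.

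\begin{lemma}\label{large}
As $j\to\infty$, locally uniformly in $E\in\C$,
\[
u_j^\pm(R,E)\to1,\qquad Rm_j^{-1}\partial_ru_j^\pm(R,E)\to\pm1.
\]
\end{lemma}

\begin{proof}
Let $m=m_j$ be large. We have $|n(n\pm2m)|\geqslant m/2$ for all $n\geqslant1$, with at most one exception. The exceptional $n$ exceeds $m$, and for it \eqref{family} gives the lower bound $\e^{-Cm}$, with a new constant $C$. By induction, with $\delta=O(m^{-1/2})$, we obtain $|a_n|R^n\leqslant\delta^n$ for $n\leqslant m$ and $|a_n|R^n\leqslant\e^{Cm}\delta^n$ for $n>m$. Hence $\sum_{n\geqslant1}n|a_n|R^n\to0$.
\end{proof}

\subsection{The decaying solution}

Recall the definition \eqref{G} of $G_j$, and put
\[
E(\nu):=-\frac{\beta^2}{4\nu^2},\qquad
c_j:=(\beta R)^{2m_j}\frac{\Gamma(1-2m_j)}{\Gamma(1+2m_j)},\qquad
t_j(z):=\frac{1+q_jz}{q_j+z}.
\]
The reflection formula for the gamma function yields the identity of meromorphic functions
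\begin{equation}\label{reflection}
\nu^{-2m_j}\frac{\Gamma(\frac12+m_j-\nu)}{\Gamma(\frac12-m_j-\nu)}
=\frac{\cos\pi(\nu+m_j)}{\cos\pi(\nu-m_j)}\,G_j(\nu)=t_j(\e^{2\pi\i\nu})\,G_j(\nu).
\end{equation}
In what follows $u_j^--\xi u_j^+$ stands for $u_j^+$ when $\xi=\infty$.

\begin{lemma}\label{decaying}
\begin{enumerate}
\item[(i)] Let $\Re(\nu)>0$ and $E=E(\nu)$. The solutions of \eqref{radial} which are square integrable near infinity are the multiples of $u_j^--c_jt_j(\e^{2\pi\i\nu})G_j(\nu)u_j^+$.
\item[(ii)] Let $E=0$, and let $w_j(z)$ be the logarithmic derivative of $u_j^--c_jt_j(z)u_j^+$ at $r=R$. Then $w_j$ is a M\"obius map of the unit disc onto the upper half-plane.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the index $j$. In the notation of \cite[Sec.~2.3 and 2.4]{DR} the decaying solution is $\mathcal K_{\nu,m}(\beta r/\nu)$, and
\[
\mathcal K_{\nu,m}=\frac{\pi}{\sin(2\pi m)}\Big(\frac{\mathcal I_{\nu,-m}}{\Gamma(\frac12+m-\nu)}-\frac{\mathcal I_{\nu,m}}{\Gamma(\frac12-m-\nu)}\Big).
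\]
Moreover, $\mathcal I_{\nu,\pm m}(\beta r/\nu)=(\beta R/\nu)^{\frac12\pm m}u^\pm/\Gamma(1\pm2m)$. Together with \eqref{reflection} this gives (i).

For $E=0$ the function $v=u^--ct(z)u^+$ is a non-zero multiple of
\[
\sqrt r\,\Big(J_{-2m}(2\sqrt{\beta r})-t(z)J_{2m}(2\sqrt{\beta r})\Big).
\]
As $t(0)=\e^{-2\pi\i m}$, for $z=0$ it is a multiple of $\sqrt r H^{(1)}_{2m}(2\sqrt{\beta r})$. The quantity $\Im(\bar v\,\partial_rv)$ does not depend on $r$, and it is positive by the asymptotics of the Hankel function. Thus $\Im\big(w(0)\big)>0$.

Now let $|z|=1$. If $m$ is real, then $c$, $t(z)$ and $u^\pm$ are real. If $m$ is imaginary, then $|ct(z)|=1$ and $u^-=\overline{u^+}$. In both cases $v$ is proportional to a real function, so that $w(z)\in\R\cup\{\infty\}$. This proves (ii).
\end{proof}

Let $\cX$ be the Banach space of sequences with the norm
\[
\|g\|:=\sum_j(1+|m_j|)^{-3|m_j|}|g_j|,
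\]
and let $\Sigma_\rho:=\{\nu\mid|\nu|>\rho,\ |\arg\nu|<\frac34\pi\}$. By \eqref{family} and Stirling's formula,
\begin{equation}\label{cj}
|c_j|=\frac{\pi(\beta R)^{2m_j}}{|\sin(2\pi m_j)|\,\Gamma(2m_j)\Gamma(1+2m_j)}\leqslant C^{m_j}m_j^{-4m_j}\qquad\text{for large }j.
\end{equation}
In particular, $g\mapsto(c_jg_j)$ is bounded from $\cX$ to $\ell^1$.

\begin{lemma}\label{Glimit}
For large $\rho$, the map $G=(G_j)$ is holomorphic from $\{\Re(\nu)>0\}\cup\Sigma_\rho$ to $\cX$. Moreover, $G(\nu)\to\one$ in $\cX$ as $\nu\to\infty$ in $\Sigma_\rho$.
\end{lemma}

\begin{proof}
Both statements hold for each component. Replacing $m$ by $m+1$ multiplies the quotient \eqref{G} by $1-(m+\frac12)^2/\nu^2$. For real $m_j$ we can thus reduce to $m\in[0,1]$, and we get
\[
|G_j(\nu)|\leqslant C_\epsilon(1+m_j^2/\epsilon^2)^{m_j},\qquad\nu\in\Sigma_\epsilon.
\]
The right-hand side belongs to $\cX$, so dominated convergence applies.
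\end{proof}

\subsection{Analytic relations between gamma quotients}

For a finitely supported function $\vartheta:\R\to\C$ and $g\in\cX$ we define $\e^\vartheta g\in\cX$ by
\begin{equation}\label{action}
(\e^\vartheta g)_j:=\exp\big(\sin(2\pi m_j)\,\vartheta(\gamma_j)\big)\,g_j .
\end{equation}
Thus channels with different cosines are rescaled independently.

\begin{proposition}\label{independence}
Let $h$ be holomorphic near $(0,\one)\in\C\times\cX$. Suppose that $h\big(E(\nu_n),G(\nu_n)\big)=0$ for distinct positive numbers $\nu_n\to\infty$ with $\sum\nu_n^{-1}=\infty$. Then there exists $\rho$ such that, for every $\nu>\rho$ and every finite set $\cC\subset\R$,
\[
h\big(E(\nu),\e^\vartheta G(\nu)\big)=0
\]
for all sufficiently small $\vartheta$ supported in $\cC$.
\end{proposition}

\begin{proof}
Let $\cB$ be an open ball centred at $(0,\one)$ on which $h$ is holomorphic. Choose $\rho$ so that $\big(E(\nu),G(\nu)\big)\in\cB$ for $\nu\in\Sigma_\rho$. Let $\cR$ be the space of holomorphic functions on $\cB$ which vanish at all these points.

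By the Blaschke condition, a bounded holomorphic function on a right half-plane is zero if it vanishes at the points $\nu_n$, or at points of the form $\zeta+n$ with $\zeta\in\C$ fixed and $n\in\N$ large. Since $h$ is bounded near the centre of $\cB$ and $\Sigma_\rho$ is connected, we obtain $h\in\cR$.

Put
\[
\tau_j(z):=q_jt_j(z)=\frac{1+q_jz}{1+q_j^{-1}z}
=\exp\Big(\sum_{n=1}^\infty\frac{2\i(-1)^{n-1}}{n}\sin(2\pi nm_j)\,z^n\Big).
\]
The numbers $q_j^{\pm1}$ are bounded, so $\tau$ is holomorphic near $z=0$ with values in $\ell^\infty$. If $\nu$ is large and $|\arg\nu-\frac\pi2|<\frac\pi4$, then $-\nu=\e^{-\i\pi}\nu$ lies in $\Sigma_\rho$. By \eqref{reflection},
\[
E(-\nu)=E(\nu),\qquad G(-\nu)=\tau(\e^{2\pi\i\nu})\,G(\nu).
\]
Hence every $f\in\cR$ satisfies $f\big(E(\nu),\tau(\e^{2\pi\i\nu})G(\nu)\big)=0$ for such $\nu$. By analytic continuation this holds on $\{\Im(\nu)>y,\ \arg\nu<\frac34\pi\}$ for some large $y$.

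Fix a small $z=\e^{2\pi\i\zeta}$. The function $\nu\mapsto f\big(E(\nu),\tau(z)G(\nu)\big)$ is bounded on a right half-plane and vanishes at the points $\zeta+n$. Therefore it is zero. It follows that all Taylor coefficients in $z$ of $f\big(E,\tau(z)g\big)$ belong to $\cR$.

Introduce the commuting vector fields
\[
D_n:=\sum_j\sin(2\pi nm_j)\,g_j\partial_{g_j}.
\]
The coefficient of $z^n$ is a non-zero multiple of $D_nf$, plus a polynomial in $D_1,\dots,D_{n-1}$ applied to $f$. By induction, $D_n\cR\subset\cR$ for all $n$.

Now fix $f\in\cR$ and $\nu\in\Sigma_\rho$, and let $d_j$ be the value of $\sin(2\pi m_j)g_j\partial_{g_j}f$ at $\big(E(\nu),G(\nu)\big)$. As $\cX$ is a weighted $\ell^1$ space, we have $\sum|d_j|<\infty$. The relations $D_nf\in\cR$ give
\[
\sum_jd_j\,U_{n-1}(\gamma_j)=0,\qquad n\geqslant1,
\]
where $U_{n-1}(\cos\phi)=\sin(n\phi)/\sin\phi$ are the Chebyshev polynomials. The finite measure $\sum d_j\delta_{\gamma_j}$ has compact support in $\R$ and annihilates all polynomials. Hence it is zero. In other words, for each $\gamma\in\R$ the vector field
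\[
\sum_{j:\,\gamma_j=\gamma}\sin(2\pi m_j)\,g_j\partial_{g_j}
\]
preserves $\cR$. These fields generate the action \eqref{action}. Consequently all derivatives of $\vartheta\mapsto h\big(E(\nu),\e^\vartheta G(\nu)\big)$ vanish at $\vartheta=0$.
\end{proof}

\section{The inverse problem}\label{inverse}

\subsection{Preliminaries}

Let $V\in\cP$. In order to treat both kinds of tails at once, we work in a subspace $\h\subset L^2(\bS^2)$. Either $\h=L^2(\bS^2)$, or $V$ is invariant under rotations about the third axis and $\h$ is one of the \emph{sectors}
\[
\h_M:=\{f(\theta)\cos(M\varphi)\}\subset L^2(\bS^2),\qquad M\in\N.
\]
We denote by $H_\h$ the restriction of $H$ to $L^2(r^2\mathrm dr)\otimes\h$, and we set $\h^1:=\h\cap H^1(\bS^2)$. Let $(e_j)$ be a real orthonormal basis of $\h$ with $Ae_j=m_j^2e_j$. All matrices refer to this basis.

We say that the pair $(V,\h)$ is \emph{regular} if these $m_j$ satisfy (A1) and the matrix of $J$ on $\h$ is connected. Until the end of Subsection \ref{common} all pairs are regular. By the min-max principle, $m_j^2$ differs by $O(1)$ from the corresponding eigenvalue $(\ell+\frac12)^2$ of $-\Delta_{\bS^2}+\frac14$. Hence Section \ref{special} applies, and $q_j\to-1$. In particular,
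\begin{equation}\label{tlimit}
t_j(z)\to-1\quad\text{locally uniformly on }\C\setminus\{1\}.
\end{equation}

We choose $R>2$ so that \eqref{tail} holds for $r\geqslant R-1$, and so that $0$ is not an eigenvalue of the Dirichlet realization $H_{\mathrm D}$ of $-\Delta+V$ in the ball $B=\{r<R\}$. Dirichlet eigenvalues decrease strictly with $R$, so the last requirement excludes only countably many radii. When two potentials are compared, we use the same $R$ for both.

\subsection{The Dirichlet-to-Neumann operator}

Let $E\notin\sigma(H_{\mathrm D})$ and $L:=-\Delta+V-E$. For $f\in C^\infty(\bS^2)$ we solve $L\psi=0$ in $B$ with $R\psi(R\omega)=f(\omega)$, and we set
\[
\Lambda(E)f:=\partial_r(r\psi)\big|_{r=R}.
\]
Let $\phi_f\in H^2(B)$ be any function with the same boundary values as $\psi$, and let $\phi_g$ correspond in the same way to $g$. Then $\psi=\phi_f-(H_{\mathrm D}-E)^{-1}L\phi_f$, and Green's formula gives
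\begin{equation}\label{green}
\langle g|\Lambda(E)f\rangle=\big\langle g\big|\partial_r(r\phi_f)|_{r=R}\big\rangle+\langle\phi_g|L\phi_f\rangle-\big\langle L\phi_g\big|(H_{\mathrm D}-E)^{-1}L\phi_f\big\rangle .
\end{equation}

\begin{lemma}\label{DN}
\begin{enumerate}
\item[(i)] On $\h$, the difference $\Lambda(E)-R^{-1}\diag(m_j)$ extends to a bounded operator with a symmetric matrix. It is meromorphic in $E$, with poles of finite rank. For real $E$ the operator $\Lambda(E)$ is self-adjoint on $\h^1$.
\item[(ii)] Let $k_n:=(\pi n+\i)/R$. For $f,g\in C^\infty(\bS^2)$,
\[
\lim_{n\to\infty}\frac{\i}{k_n}\langle g|\Lambda(k_n^2)f\rangle=\frac{\langle g|(\cosh2+J)f\rangle}{\sinh2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we use harmonic extensions in \eqref{green}. The first term is then given by $R^{-1}\big((-\Delta_{\bS^2}+\frac14)^{1/2}+\frac12\big)$. This differs from $R^{-1}\diag(m_j)$ by a bounded operator, because $a$ is bounded and the square root is operator monotone. The maps $f\mapsto\phi_f$ and $f\mapsto V\phi_f$ are bounded from $L^2(\bS^2)$ to $L^2(B)$, since $V$ is square integrable and bounded near $\partial B$. This implies (i).

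For (ii) we write $k=k_n$ and note that $\|(H_{\mathrm D}-k^2)^{-1}\|\leqslant C/|k|$. First take $\phi_f=r^{-1}\chi(r)\e^{\i k(R-r)}f$, where $\chi$ equals $1$ near $R$ and is supported in $r>R-1$. Then $\|L\phi_f\|\leqslant C|k|\|f\|_{H^2}$, and \eqref{green} gives
\[
|\langle g|\Lambda(k^2)f\rangle|\leqslant C|k|\,\|f\|_{H^2}\|g\|_{H^2}.
\]
It is therefore enough to consider spherical harmonics.

For $f$ of degree $\ell$ we take
\[
\phi_f=\frac{\mathcal J(kr)}{r\mathcal J(kR)}f,\qquad \mathcal J(s):=\sqrt{\frac{\pi s}{2}}J_{\ell+\frac12}(s).
\]
We have $\mathcal J(s)=\sin(s-\frac{\pi\ell}2)+o(1)$ as $\Re(s)\to\infty$ with $\Im(s)$ bounded. Thus the first term of \eqref{green}, multiplied by $\i/k$, tends to $\coth(1)\langle g|f\rangle$ for even $\ell$ and to $\tanh(1)\langle g|f\rangle$ for odd $\ell$. This is the stated limit. Furthermore, $L\phi_f=V\phi_f$ and $|\phi_f|\leqslant C\min\{|k|,r^{-1}\}$. Hence $\|\phi_f\|=O(1)$, and $\|L\phi_f\|=o(|k|)$ by dominated convergence. The other two terms are therefore $o(|k|)$.
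\end{proof}

We shall use the following known result. It is due to \cite{SU} for bounded potentials; for unbounded ones see \cite{Ch,DKS}.

\begin{theorem}\label{calderon}
Let $B\subset\R^3$ be a ball and $V,V'\in L^s(B)$ with $s>\frac32$. Suppose that $0$ is a Dirichlet eigenvalue of neither $-\Delta+V$ nor $-\Delta+V'$. If $\Lambda(0)=\Lambda'(0)$, then $V=V'$ in $B$.
\end{theorem}

\subsection{The eigenvalue equation}

Let $\xi\in\ell^1$. We say that $f\in\h^1$ solves the \emph{boundary problem} $(E,\xi)$ if there are numbers $\alpha_j$ such that
\begin{equation}\label{problem}
\big(f_j,(\Lambda(E)f)_j\big)=\alpha_j\big(v_j(R),\partial_rv_j(R)\big),\qquad v_j:=u_j^--\xi_ju_j^+,
\end{equation}
for all $j$. We also allow one of the $\xi_j$ to be infinite. For finite $\xi$, \eqref{problem} amounts to $\cD(E,\xi)\alpha=0$, where
\[
\cD(E,\xi):=\Lambda(E)\,\diag\big(v_j(R)\big)-\diag\big(\partial_rv_j(R)\big):\ \h^1\to\h .
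\]
By Lemmas \ref{large} and \ref{DN}, this is a compact perturbation of $2R^{-1}\diag(m_j)$. So it is a Fredholm operator of index $0$.

For $z\in\C\setminus\{1\}$ and $g\in\cX$ we put
\[
\xi_j(z,g):=c_jt_j(z)g_j,\qquad\xi^0:=\xi(0,\one).
\]
A solution of the problem $(0,\xi^0)$ satisfies $(\Lambda(0)f)_j=w_j(0)f_j$. Since $\Lambda(0)$ is self-adjoint and $\Im\big(w_j(0)\big)>0$, it is zero. Thus $\cD(E,\xi^0)$ is invertible for $E$ near $0$, and we can define the Fredholm determinant
\[
\Phi(E,\xi):=\det\big(\cD(E,\xi^0)^{-1}\cD(E,\xi)\big).
\]
It is holomorphic for $E$ near $0$ and $\xi\in\ell^1$, and it vanishes exactly when \eqref{problem} has a non-zero solution. It is affine in each $\xi_j$, and the coefficient of $\xi_j$ plays the same role for $\xi_j=\infty$. By \eqref{tlimit}, $\Phi\big(E,\xi(z,g)\big)$ is meromorphic in $z\in\C\setminus\{1\}$.

Fix $z_0\neq1$ with $|z_0|=1$, and a small disc $\bD$ around it. At most one $t_j$ has a pole at $z_0$. We set $\epsilon=1$ if there is such a pole and $\epsilon=0$ otherwise, and we define the holomorphic function
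\[
F(E,z,g):=(z-z_0)^\epsilon\,\Phi\big(E,\xi(z,g)\big),\qquad z\in\bD.
\]
Note that $F(0,\cdot,\one)$ is not identically zero, because $\Phi(0,\xi^0)=1$.

\begin{lemma}\label{criterion}
Let $\Re(\nu)$ be large and $\e^{2\pi\i\nu}\in\bD$. Then $E(\nu)$ is an eigenvalue of $H_\h$ if and only if $F\big(E(\nu),\e^{2\pi\i\nu},G(\nu)\big)=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{decaying}(i), the trace of an eigenfunction on $\partial B$ solves \eqref{problem} with $\xi=\xi\big(\e^{2\pi\i\nu},G(\nu)\big)$. The trace is non-zero because $E(\nu)\notin\sigma(H_{\mathrm D})$.

Conversely, given a non-zero solution of \eqref{problem}, we extend the interior solution by $r^{-1}\sum\alpha_jv_j(r)e_j$. Since $\Re(E)<0$, for large $j$ we have
\[
\Big(m_j^2-\frac14\Big)\frac1{r^2}-\frac\beta r-\Re(E)\geqslant\frac12\Big(\frac{m_j^2}{r^2}+|\Re(E)|\Big).
\]
Integration by parts then shows that the squared $H^1$ norm of the $j$th term is $O(m_j|\alpha_j|^2)$. The terms are orthogonal for an equivalent norm, so the series converges in $H^1$. We obtain a weak solution in $H^1(\R^3)$, that is, an eigenfunction.
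\end{proof}

\subsection{Existence of Rydberg series}

\begin{proposition}\label{existence}
If $(V,\h)$ is regular, then $H_\h$ has Rydberg series with infinitely many different quantum defects modulo $1$.
\end{proposition}

\begin{proof}
Call $z_0=\e^{-2\pi\i\mu}\neq1$, with $\mu$ real, a \emph{threshold root} if the problem $\big(0,\xi(z_0,\one)\big)$ has a non-zero solution. The functions $s\mapsto F\big(E(n+s),\e^{2\pi\i s},G(n+s)\big)$ converge near $s=-\mu$ to $F(0,\e^{2\pi\i s},\one)$. By Hurwitz's theorem and Lemma \ref{criterion}, a threshold root yields eigenvalues $E(\nu_n)$ with $\nu_n-n\to-\mu$. The numbers $\nu_n$ are real because $H_\h$ is self-adjoint. It is thus enough to find infinitely many threshold roots.

Suppose that there are none near $z=1$. By Lemma \ref{decaying}(ii), each function $\phi\mapsto w_j(\e^{\i\phi})$ is increasing and has one pole per period. The pole is the solution of $c_jt_j(z)u_j^+(R,0)=u_j^-(R,0)$. We have $c_j\to0$, $t_j(1)=1$ and \eqref{tlimit}. So the poles tend to $z=1$, and differ from $1$ for large $j$.

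For $\phi\in\,]0,2\pi[$ away from the poles, the operator
\[
K(\phi):=\Lambda(0)-\diag\big(w_j(\e^{\i\phi})\big)
\]
is self-adjoint and bounded from below, and it has a compact resolvent. Let $n(\phi)$ be the number of its negative eigenvalues. Near the two ends of $]0,2\pi[$ the operator $K(\phi)$ is invertible, so $n$ is constant between consecutive poles.

Consider a pole near one of the ends, and let $I$ be the finite set of channels which are singular there. The compression of $K$ to the other channels is invertible at the pole, since the pole is not a threshold root. The Schur complement on $I$ equals $-\diag(w_j)+O(1)$. It is negative definite just before the pole and positive definite just after it. Hence $n$ drops by $\#I$ at the pole. As $n\geqslant0$, the poles cannot accumulate at $2\pi$. They accumulate therefore at $0$, and $n(\phi)\to\infty$ as $\phi\searrow0$.

On the other hand, for large $j$ and $|z|=1$ we have $|c_jt_j(z)|\leqslant\frac12$ outside the arc $|z+q_j|<4|c_j|$. By \eqref{cj} and (A1), $\sum|c_j|/|1+q_j|<\infty$. Thus for large $j_0$ the arcs with $j>j_0$ have finite total measure with respect to $\mathrm d\phi/\phi$. There are therefore arbitrarily small $\phi$ which avoid these arcs and all poles. For such $\phi$, Lemma \ref{large} gives $w_j(\e^{\i\phi})\leqslant0$ for all $j>j_0$. If $j_0$ is large enough, Lemma \ref{DN}(i) shows that $K(\phi)$ is positive on these channels. Hence $n(\phi)$ is bounded along these $\phi$, which is a contradiction.
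\end{proof}

\subsection{Operators with a common Rydberg series}\label{common}

The next statement is the central step of the paper.

\begin{theorem}\label{core}
Let $(V,\h)$ and $(V',\h')$ be regular pairs with $\beta=\beta'$. Let $\mathcal N$ be a set of positive integers with $\sum_{n\in\mathcal N}n^{-1}=\infty$. Suppose that $H_\h$ and $H'_{\h'}$ have common eigenvalues $E(\nu_n)$, $n\in\mathcal N$, with $\nu_n-n\to-\mu\notin\Z$. Then there is a real unitary operator $T:\h\to\h'$ such that
\[
TA=A'T,\qquad TJ=JT,\qquad T\Lambda(E)=\Lambda'(E)T\quad\text{for }E\notin\sigma(H_{\mathrm D})\cup\sigma(H'_{\mathrm D}).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: a common root which persists.} Let $z_0=\e^{-2\pi\i\mu}$. By Lemma \ref{criterion} and continuity, $F(0,z_0,\one)=0$. We shrink $\bD$ so that $z_0$ is the only zero of $F(0,\cdot,\one)$ in its closure. For $(E,g,g')$ near $(0,\one,\one)$ we put
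\[
h(E,g,g'):=\prod_{z\in\bD:\ F(E,z,g)=0}F'(E,z,g'),
\]
where zeros are counted with multiplicity. The number of factors is constant, and their power sums are contour integrals over $\partial\bD$. Hence $h$ is holomorphic. It vanishes at $\big(E(\nu_n),G(\nu_n),G'(\nu_n)\big)$ for large $n\in\mathcal N$.

We apply Proposition \ref{independence} to the disjoint union of the two families of channels. For all large real $\nu$, with $E=E(\nu)$, we obtain
\begin{equation}\label{persist}
F\big(E,\cdot,\e^\vartheta G(\nu)\big)\ \text{ and }\ F'\big(E,\cdot,\e^\vartheta G'(\nu)\big)\ \text{ have a common zero in }\bD,
\end{equation}
whenever $\vartheta$ is supported in a given finite set and is small enough.

From now on we write
\[
\xi_j:=\xi_j\big(0,G(\nu)\big)=c_jq_j^{-1}G_j(\nu),\qquad v_j:=u_j^--\xi_ju_j^+.
\]
The operator $\cD(E,\xi)$ is invertible for large $\nu$, because $\xi\to\xi^0$. We call a large real $\nu$ \emph{good} if for both pairs none of the numbers $G_j(\nu)$ and $v_j(R)$ is zero, and if every matrix element of $\Lambda$ or $\Lambda'$ which vanishes at $E(\nu)$ vanishes identically. The functions $G_j$ and $v_j(R)$ are analytic in $\nu$ and have non-zero limits at infinity. So all but countably many large $\nu$ are good. For good $\nu$ the matrices $\Lambda(E)$ and $\Lambda'(E)$ are connected, by Lemma \ref{DN}(ii) and regularity. In Steps 2 to 4 we fix a good $\nu$.

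\smallskip
\emph{Step 2: the roots move.} We claim that there is a finite set $\cC_0$ of cosines with the following property: for no $z\in\bD$ does $F\big(E,z,\e^\vartheta G(\nu)\big)$ vanish for all $\vartheta$ supported in $\cC_0$.

Only the finitely many zeros for $\vartheta=0$ have to be considered. Let $z$ be one of them, and let $\mathcal S$ be the finite-dimensional space of solutions of the problem $\big(E,\xi(z,G(\nu))\big)$. Call $j$ \emph{special} if $t_j(z)\in\{0,\infty\}$. This implies $2\gamma_j=-z-z^{-1}$, so there is at most one special channel.

Suppose that $f\in\mathcal S$ has $\alpha_j(f)=0$ for all non-special $j$. Then $f$ and $\Lambda(E)f$ are supported in the special channel, and connectedness gives $f=0$. We can therefore choose a finite set $I$ of non-special channels such that the functionals $\alpha_j$, $j\in I$, form a basis of the dual of $\mathcal S$.

Choose $\vartheta$ which changes the boundary condition in every channel of $I$, and in no other channel of $(V,\h)$. Let $\tilde f$ solve the new problem. For $l\in I$ take $f\in\mathcal S$ with $\alpha_j(f)=\delta_{jl}$ for $j\in I$. The symmetry of $\Lambda(E)$ gives
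\[
\sum_j\big(f_j(\Lambda(E)\tilde f)_j-(\Lambda(E)f)_j\tilde f_j\big)=0.
\]
All terms with $j\neq l$ vanish. Hence the Cauchy data of $\tilde f$ in the channel $l$ satisfy both the old and the new boundary condition, and so they are zero. This holds for all $l\in I$. Thus $\tilde f\in\mathcal S$, and then $\tilde f=0$. The claim follows.

\smallskip
\emph{Step 3: continuation to $z=0$.} Let $\cC\supset\cC_0$ be a finite set of cosines of the two pairs, and let $\vartheta$ be supported in $\cC$. For $\gamma\in\cC$ we choose a channel with cosine $\gamma$, unprimed if possible. With its parameter $m$ we define the variable $s_\gamma:=\exp\big(\sin(2\pi m)\vartheta(\gamma)\big)$. Then $\e^\vartheta$ multiplies an unprimed component with cosine $\gamma$ by $s_\gamma$, and a primed one by $s_\gamma$ or $s_\gamma^{-1}$. We set
\[
P(z,s):=\Phi\big(E,\xi(z,\e^\vartheta G(\nu))\big).
\]
We define $P'(z,s)$ in the same way, but we also multiply it by those $s_\gamma$ which occur with the exponent $-1$. Both functions are polynomials in $s$, affine in each variable, with coefficients meromorphic in $z\in\C\setminus\{1\}$.

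On a suitable small ball arbitrarily close to $s=\one$, the zeros of $F\big(E,\cdot,\e^\vartheta G(\nu)\big)$ in $\bD$ are given by finitely many holomorphic functions of $s$. By \eqref{persist}, one of them, say $\zeta(s)$, is a common zero of both functions throughout the ball. By Step 2 it is not constant. So $\partial_{s_\gamma}\zeta\neq0$ at some point, for some $\gamma\in\cC$. We restrict to a neighbourhood of such a point, on which also $\zeta\neq z_0$.

The projection of the graph of $\zeta$ along the $s_\gamma$ axis has non-empty interior. The function
\[
\Psi:=P\,\partial_{s_\gamma}P'-P'\,\partial_{s_\gamma}P
\]
vanishes on the graph and does not depend on $s_\gamma$. Hence $\Psi=0$ for all $z$ and $s$, and in particular for $z=0$. Moreover, $\gamma$ is an unprimed cosine, since otherwise the same argument would give $P=0$.

\smallskip
\emph{Step 4: matching the channels.} From here on $z=0$. We put
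\begin{equation}\label{Neta}
N:=\Big(\Lambda(E)-\diag\Big(\frac{\partial_rv_j(R)}{v_j(R)}\Big)\Big)^{-1},\qquad
\eta_j:=\frac{2m_j\xi_j}{R\,v_j(R)^2}\neq0.
\end{equation}
The matrix $N=\diag\big(v_j(R)\big)\cD(E,\xi)^{-1}$ is symmetric, and it is connected because its inverse is. Replacing $\xi_j$ by $s\xi_j$ changes $v_j$ into $v_j-(s-1)\xi_ju_j^+$. With the Wronskian of $u_j^\pm$ we find
\begin{equation}\label{minors}
\frac{P(0,s)}{P(0,\one)}=\det\big(\delta_{ij}+Y_{ij}(s_{\gamma_j}-1)\big),\qquad
Y_{ij}:=N_{ij}\eta_j-\delta_{ij}\frac{\xi_ju_j^+(R,E)}{v_j(R)},
\end{equation}
where $i,j$ run over the unprimed channels with cosines in $\cC$. In particular,
\begin{equation}\label{mixed}
\partial_{s_{\gamma_i}}\partial_{s_{\gamma_j}}\ln P\,\big|_{s=\one}=-\eta_i\eta_jN_{ij}^2,\qquad i\neq j.
\end{equation}
Formula \eqref{mixed} holds for $P'$ as well, up to a sign which does not depend on $\nu$.

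Any finite set $\cC$ can be enlarged so that its unprimed channels form a connected subgraph for $N$ with at least two vertices. We consider only such sets. The factors of a polynomial which is affine in each variable depend on disjoint sets of variables. By \eqref{mixed}, $P$ is therefore irreducible and depends on all variables which belong to unprimed cosines. Now $\Psi=0$ shows that $P$ divides $P'\partial_{s_\gamma}P$. Hence
\[
P'=PQ,
\]
where the polynomial $Q\neq0$ depends on none of these variables.

It follows that every unprimed cosine is also a primed one. By \eqref{mixed} for $P'$, no edge of $N'$ joins the corresponding primed channels to the remaining ones. Since $N'$ is connected, there are no remaining ones. We can thus number the channels so that $\gamma_j=\gamma_j'$ for all $j$. Then $Q$ is constant, and
\begin{equation}\label{squares}
\eta_i\eta_jN_{ij}^2=\pm\,\eta_i'\eta_j'(N_{ij}')^2,\qquad i\neq j.
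\end{equation}

\smallskip
\emph{Step 5: equality of the parameters.} Suppose that $m_i\neq m_i'$ for some $i$, and choose $j\neq i$ with $N_{ij}\neq0$ at some good $\nu$. By Lemmas \ref{large}, \ref{Glimit} and \ref{DN}(i), the meromorphic Fredholm theorem applies to $\cD\big(E(\nu),\xi\big)$ on $\Re(\nu)>0$. So all quantities in \eqref{squares} are meromorphic on this half-plane. The identity holds for all good $\nu$, and hence everywhere. By \eqref{Neta},
\begin{equation}\label{ratio}
\frac{G_i(\nu)G_j(\nu)}{G_i'(\nu)G_j'(\nu)}
\end{equation}
is then the square of a meromorphic function on $\Re(\nu)>0$.

A cosine greater than $1$ determines the parameter uniquely. Thus $m_i$ and $m_i'$ are positive, and their sum or their difference is a non-zero integer. The larger of the two, say $m$, exceeds $\frac12$. In the right half-plane, $G_l$ has no poles, and its zeros are the points of $m_l-\frac12-\N$, all of them simple. At $\nu=m-\frac12$ exactly one of $G_i$ and $G_i'$ vanishes. Neither $G_j$ nor $G_j'$ vanishes there, because $\gamma_j\neq\gamma_i$. So \eqref{ratio} has a simple zero or a simple pole, which is impossible. We conclude that $m_j=m_j'$ for all $j$.

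\smallskip
\emph{Step 6: conclusion.} The quantities $u_j^\pm$, $\xi_j$, $v_j$ and $\eta_j$ are now the same for both pairs, and no exponent $-1$ occurs in Step 3. By \eqref{minors}, $Y$ and $Y'$ have the same finite principal minors. The same then holds for $N$ and $N'$.

We recall the argument of \cite{ES}. The minors of orders $1$ and $2$ give $N'_{jj}=N_{jj}$ and $N'_{ij}=\varepsilon_{ij}N_{ij}$ with $\varepsilon_{ij}=\pm1$. The minor of a chordless cycle equals $\pm2$ times the product of the entries along the cycle, plus terms which involve only diagonal entries and squares. So the product of the $\varepsilon_{ij}$ is $1$ along every chordless cycle, and hence along every cycle. This means that $\varepsilon_{ij}=\varepsilon_i\varepsilon_j$ on all edges, for some signs $\varepsilon_j$.

Let $Te_j:=\varepsilon_je_j'$. Then $TA=A'T$ and $TN=N'T$, so $T\Lambda(E)=\Lambda'(E)T$ at $E=E(\nu)$. Signs of this kind exist for every good $\nu$. By analyticity, $\Lambda'_{ij}=\pm\Lambda_{ij}$ with a sign independent of $E$. By the definition of a good point, the operator $T$ obtained at one good $\nu$ therefore works for all $E$. Finally, Lemma \ref{DN}(ii) gives $TJ=JT$.
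\end{proof}

\subsection{Potentials without symmetry}

\begin{lemma}\label{weyl}
For $V\in\cP$, the number of eigenvalues of $H$ below $E$ is asymptotic to $\frac1{24}\beta^3|E|^{-3/2}$ as $E\nearrow0$.
\end{lemma}

\begin{proof}
For $V=-\beta/r$ this follows from the Balmer formula. In general, for any $\epsilon>0$ we have $|V+\beta/r|\leqslant\epsilon/r+U$ with a compactly supported $U\in L^2(\R^3)$. The operator $K=-\epsilon\Delta-U$ has finitely many negative eigenvalues, and
\[
-(1-\epsilon)\Delta-\frac{\beta+\epsilon}r+K\leqslant H\leqslant-(1+\epsilon)\Delta-\frac{\beta-\epsilon}r-K.
\]
We apply the min-max principle and let $\epsilon\to0$.
\end{proof}

\begin{theorem}\label{main}
Let $V,V'\in\cP$, and let $a$ and $a'$ be admissible. Then $H$ and $H'$ have infinitely many Rydberg series, and the following statements are equivalent:
\begin{enumerate}
\item[(i)] $H$ and $H'$ have the same eigenvalues, with multiplicities, in some interval $]-\epsilon,0[$.
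\item[(ii)] $H$ and $H'$ have a Rydberg series in common.
\item[(iii)] $V'=V\circ O$ almost everywhere, for some $O\in\mathrm O(3)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We start from the identities
\[
A-JAJ=2b_0,\qquad [f,[g,A]]=-2\,\nabla f\cdot\nabla g,\qquad f,g\in C^\infty(\bS^2).
\]
Let $T$ be a bounded operator with $TA\subset A'T$ and $TJ=JT$. It preserves $C^\infty(\bS^2)$, which is the space of smooth vectors of both $A$ and $A'$. By induction,
\begin{equation}\label{bn}
Tb_n=b_n'T,\qquad n\in\N.
\end{equation}

First let $A'=A$, and let $T$ be a spectral projection of $A$ commuting with $J$. By \eqref{bn}, (A2) and the Stone--Weierstrass theorem, $T$ commutes with $C(\bS^2)$. It is thus the multiplication by the smooth function $T1$, and so it is $0$ or the identity. This shows that $\big(V,L^2(\bS^2)\big)$ is regular, and similarly for $V'$. Proposition \ref{existence} provides the Rydberg series.

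Clearly (iii) implies (i). If (i) holds, then $\beta=\beta'$ by Lemma \ref{weyl}, and (ii) follows.

Assume (ii). Then $\beta=\beta'$ by \eqref{rydberg}. Let $T$ be given by Theorem \ref{core}. By \eqref{bn} and (A2), the map $f\mapsto TfT^{-1}$ is an automorphism of $C(\bS^2)$. It has the form $f\mapsto f\circ O$ for a homeomorphism $O$ of the sphere. Consequently $Tf=w\,(f\circ O)$, where $w=T1$ is real and smooth. The identity $1=w\,\big((T^{-1}1)\circ O\big)$ shows that $w$ has no zeros. Hence $f\circ O$ is smooth whenever $f$ is, and $O$ is smooth. The formula for the double commutator gives
\[
\nabla(f\circ O)\cdot\nabla(g\circ O)=(\nabla f\cdot\nabla g)\circ O .
\]
Thus $O$ is an isometry, that is, $O\in\mathrm O(3)$. Since $T$ is unitary, $w$ is the constant $1$ or $-1$.

Now $TA=A'T$ means that $a'=a\circ O$, and $T\Lambda(0)=\Lambda'(0)T$ means that $V'$ and $V\circ O$ have the same Dirichlet-to-Neumann operator. Theorem \ref{calderon} yields (iii).
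\end{proof}

\subsection{A charge and a dipole}

Let $\cP_{\rm dip}$ consist of those $V\in\cP$ which are invariant under rotations about the third axis, have $a=p\cos\theta$ with $p>0$, and for which $(x_1^2+x_2^2)V$ is locally bounded. Point nuclei on the axis are allowed. The sign of $p$ only fixes the orientation of the axis.

\begin{lemma}\label{regdip}
There is a countable set $\mathcal E\subset\,]0,\infty[$ such that $(V,\h_M)$ is regular for all $M\in\N$ and all $V\in\cP_{\rm dip}$ with $p\notin\mathcal E$.
\end{lemma}

\begin{proof}
In the basis of spherical harmonics of degrees $\ell\geqslant M$, the operator $A$ on $\h_M$ is a Jacobi matrix. Its diagonal entries are $(\ell+\frac12)^2$, and the entry between $\ell-1$ and $\ell$ is $p\kappa_\ell$, where
\[
\kappa_\ell=\Big(\frac{\ell^2-M^2}{4\ell^2-1}\Big)^{1/2}.
\]
Moreover,
\begin{equation}\label{split}
\tfrac12(A+JAJ)=-\Delta_{\bS^2}+\tfrac14,\qquad\tfrac12(A-JAJ)=p\cos\theta .
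\end{equation}
A projection which commutes with $A$ and $J$ is therefore diagonal in this basis and commutes with $\cos\theta$. So it is trivial, and the matrix of $J$ is connected.

The eigenvalues $m_\ell^2(p)$ are simple and real analytic in $p$. By the min-max principle, each of them tends to $-\infty$ as $p\to\infty$. Any two of the analytic functions $\cos\big(2\pi m_\ell(p)\big)$ are thus distinct and greater than $1$ for large $p$. Hence there is a countable set $\mathcal E$ outside of which, in each sector, the cosines are distinct and differ from $\pm1$.

It remains to bound the sines from below for large $\ell$. By analytic perturbation theory, $m_\ell^2(p)-(\ell+\frac12)^2$ is holomorphic and bounded by $\ell/2$ for $|p|\leqslant\ell/2$. It is even in $p$, since $J$ reverses the sign of $\cos\theta$. Cauchy's estimates give, for fixed $p$ and $M$,
\[
m_\ell^2-\Big(\ell+\frac12\Big)^2=p^2\Big(\frac{\kappa_\ell^2}{2\ell}-\frac{\kappa_{\ell+1}^2}{2\ell+2}\Big)+O(\ell^{-3})=\frac{p^2}{8\ell^2}+O(\ell^{-3}).
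\]
So $|\sin(2\pi m_\ell)|$ is of the exact order $\ell^{-3}$, and (A1) holds on $\h_M$.
\end{proof}

\begin{theorem}\label{dipole}
Let $V,V'\in\cP_{\rm dip}$ with $p,p'\notin\mathcal E$. If $H$ and $H'$ have the same eigenvalues, with multiplicities, in some interval $]-\epsilon,0[$, then $V=V'$ almost everywhere.
\end{theorem}

\begin{proof}
By Lemma \ref{weyl}, $\beta=\beta'$. The eigenvalues are not labelled by sectors, so we first show that only finitely many sectors can contribute to a Rydberg series.

We have $|V'+\beta/r|\leqslant C/(r\sin\theta)^2$. For large $M'$, the operator $H'_{\h_{M'}}$ thus lies between the two Coulomb operators in which $M'$ is replaced by $M_\pm=(M'^2\pm C)^{1/2}$. They separate into Whittaker operators with $m\in M_\pm+\frac12+\N$. By \cite[Sec.~3.5]{DR}, their eigenvalues are $E(M_\pm+n)$, $n\geqslant1$, with multiplicity $n$. By the min-max principle, every negative eigenvalue $E(\nu)$ of $H'_{\h_{M'}}$ satisfies $\mathrm{dist}(\nu,\Z)=O(1/M')$.

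Fix $M$, and take a Rydberg series $(E_n)$ of $H_{\h_M}$. Its quantum defect is not an integer. So for large $n$ its terms are eigenvalues of finitely many operators $H'_{\h_{M'}}$. For one value of $M'$, the corresponding indices satisfy $\sum n^{-1}=\infty$. Let $T:\h_M\to\h_{M'}$ be given by Theorem \ref{core}.

By \eqref{split}, $T$ intertwines the spherical Laplacians. Hence $M'=M$, and $T$ is diagonal in the basis of spherical harmonics, with entries $\pm1$. It also transforms $p\cos\theta$ into $p'\cos\theta$. As $p$, $p'$ and the $\kappa_\ell$ with $\ell>M$ are positive, we get $p=p'$ and $T=\pm1$. So $\Lambda(0)=\Lambda'(0)$ on every $\h_M$. By rotation invariance this holds on all of $L^2(\bS^2)$, and we apply Theorem \ref{calderon}.
\end{proof}

We close with the limits of these results. In Theorem \ref{main} both tails are assumed admissible, and \eqref{tail} has to hold exactly outside some ball. The purely Coulombic tail $a=0$ is not covered, because all $G_j$ are then polynomials in $E$. For a dipole tail with a core without symmetry, $A$ has double eigenvalues, and the boundary conditions can only be varied in pairs. We do not know whether uniqueness holds in these two cases. Finally, the proof uses analytic continuation and gives no stability estimate.

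\appendix

\section{Genericity of admissible tails}

\begin{proposition}\label{generic}
There is a residual set of functions $a\in C^\infty(\bS^2,\R)$ such that $a+c$ is admissible for almost every $c\in\R$.
\end{proposition}

\begin{proof}
By \cite{Al}, all eigenvalues of $A$ are simple for a residual set of $a$. For such $a$ put $m_j(c)=(m_j^2+c)^{1/2}$. The functions $\cos\big(2\pi m_j(c)\big)$ are entire in $c$. Any two of them are distinct and greater than $1$ for very negative $c$. So outside a countable set of $c$ the cosines are distinct and the sines are non-zero. On a bounded interval and for large $j$, the set where $|\sin(2\pi m_j(c))|<\e^{-m_j}$ has measure $O(m_j\e^{-m_j})$. The Borel--Cantelli lemma gives (A1) for almost every $c$.

Condition (A2) does not depend on $c$. We show that $(b_0,\dots,b_4)$ is injective for a residual set of $a$. Separating all pairs in a compact set of pairs of distinct points is an open condition. Injectivity is thus a $G_\delta$ condition, and it remains to prove density.

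We add to $b_0$ an odd polynomial of a fixed, sufficiently high degree. By interpolation, such polynomials realize arbitrary $4$-jets at any two points $\omega_2\neq\pm\omega_1$. We have $b_1=|\nabla b_0|^2$, and for $n\geqslant2$
\[
b_n=2\,\nabla^nb_0(\nabla b_0,\dots,\nabla b_0)+\text{terms with derivatives of order less than }n.
\]
Where $\nabla b_0\neq0$, the map from the $4$-jet of $b_0$ to $(b_0,\dots,b_4)$ is therefore a submersion.

Suppose that $\omega_2\neq\pm\omega_1$ are not separated. Then both are critical points of $b_0$, or neither is. In the first case $\nabla b_0(\omega_1)=0$, $\nabla b_0(\omega_2)=0$ and $b_0(\omega_1)=b_0(\omega_2)$. In the second case we use $b_n(\omega_1)=b_n(\omega_2)$ for $n\leqslant4$. Either way we have five independent equations, while the pairs form a manifold of dimension $4$.

Suppose next that $\omega$ and $-\omega$ are not separated. The functions $b_0$, $b_2$ and $b_4$ are odd, so they vanish at $\omega$. If $\nabla b_0(\omega)\neq0$, these are three independent equations. Otherwise we use $b_0(\omega)=0$ and $\nabla b_0(\omega)=0$. Here the points form a manifold of dimension $2$.

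In each case the exceptional polynomials lie in the projection of a manifold whose dimension is smaller than that of the space of polynomials. They form a null set, which proves density.
\end{proof}

\end{document}
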